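\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Mass Gap and Analyticity for Almost Every $P(\phi)_2$ Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A convergent cluster expansion is constructed around every unregularized $P(\phi)_2$ theory of finite susceptibility, with no smallness or symmetry assumption on the polynomial. Such a theory has a unique Gibbs state, Euclidean invariance, a mass gap and tree decay, and it depends analytically on all its couplings. For every stable polynomial, this covers all values of the external field outside a closed set of measure zero.
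\end{abstract}

\textbf{keywords}
Constructive Field Theory; Cluster Expansion; Mass Gap; Connected Schwinger Function; Disagreement Percolation

\textbf{Mathematics Subject Classification}
81T08, 82B26, 60K35

\section{Introduction}

A convergent cluster expansion gives the infinite volume limit of a field theory together with its mass gap and its analytic dependence on the couplings. For the $P(\phi)_2$ models such expansions exist at weak coupling \cite{GJS}, in a large external field \cite{Sp} and at low temperature \cite{Im}. Zhao \cite{Zh} proposed a Euclidean invariant expansion, proved tree decay for a weakly coupled regularized $\phi^4$ theory, and pointed to other polynomials and to unregularized theories as the next steps.

All of these expansions need a small parameter. Without one, Fr\"ohlich and Simon \cite{FS} constructed Wightman theories for every stable $P$, but obtained no rate of clustering. For quartic $P$, the Lee--Yang theorem gives a mass gap away from the symmetric line \cite{GRS3}, and special correlation inequalities reach the critical point \cite{BD}. These tools fail for general polynomials of degree six or more. The recent sharpness theorems \cite{PV,EHL} concern even models on a fixed lattice. For general $P$ at intermediate couplings, we know of no earlier result that excludes a whole interval of external fields without a mass gap or without analyticity.

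We prove that an infinite susceptibility is the only obstruction. If the second difference of the pressure in the external field is $O(t^2)$ at a polynomial $P$, then a cluster expansion converges around the interacting theory $P$ itself. By convexity, this holds for almost every external field. Our expansion uses a grid, and Euclidean invariance is recovered from uniqueness. We do not prove that the exceptional set of fields is finite.

The proof compares two independent copies of the field, as in \cite{vdB,Sh}. Influence travels only along paths on which the copies disagree. In two dimensions such a path produces a fluctuation too large for a finite susceptibility; compare the detection of paths in noise in \cite{BP}. This bounds the influence of a boundary at distance $r$ by $C/r$. We improve that bound to exponential decay by a tortuosity argument of Aizenman--Burchard type \cite{AB}. This use of tortuosity is due to Ding and Xia \cite{DX} and to Aizenman, Harel and Peled \cite{AHP}, for the random field Ising model. The passage from mixing to a polymer expansion by coupling from the past is due to Ott \cite{Ott}, and our resampling scheme borrows from \cite{MO,MOS}. The ultraviolet estimates use ideas from \cite{DD,MW,BG} and the results on free field sign clusters in \cite{Lu,ALS}.

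\section{Expansion}

Fix $p\ge2$, and let $\mathcal P$ be the set of real polynomials of degree $2p$ with positive leading coefficient. Let $\gamma$ be the Gaussian measure on $\mathcal S'(\mathbb R^2)$ with covariance $(1-\Delta)^{-1}$. Wick ordering refers to $\gamma$. For $P\in\mathcal P$ and $g\in C_c^\infty(\mathbb R^2)$ with $0\le g\le1$, the cutoff measure and the pressure are
\begin{align}
d\nu_{P,g}\propto e^{-\int g\,\wick{P(\phi)}}d\gamma,\qquad
\alpha(P)=\lim_{R\to\infty}R^{-2}\ln\int e^{-\int_{[0,R]^2}\wick{P(\phi)}}d\gamma .
\end{align}
The pressure is finite and convex \cite{GRS1}. Let $\mathcal R$ be the set of $P\in\mathcal P$ of \emph{finite susceptibility}, meaning that for some $\chi>0$
\begin{align}\label{chi}
\alpha(P+t\phi)+\alpha(P-t\phi)-2\alpha(P)\le\chi t^2,\qquad |t|\le1 .
\end{align}
A \emph{box} is a unit square with integer corners, and a \emph{region} is a finite union of boxes. We write $|A|$ for area and $\ell_{w_1,\dots,w_n}$ for the length of the shortest tree joining $w_1,\dots,w_n$.

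\begin{theorem}\label{main}
For every $P\in\mathcal R$ there are $C,m>0$ and a probability measure $\nu_P$ with the following properties.
\begin{enumerate}
\item[(i)] Let $O$ be a bounded function of the field in a region $A$, and let $g=1$ within distance $r$ of $A$. The conditional expectation of $O$ under $\nu_{P,g}$, given the field at distance more than $r$ from $A$, differs almost surely from $\nu_P(O)$ by at most $C|A|e^{-mr}\|O\|_\infty$. In particular $\nu_{P,g}\to\nu_P$ as $\{g=1\}$ exhausts the plane, and $\nu_P$ is the only Gibbs state in the sense of \cite{GRS1}.
\item[(ii)] The measure $\nu_P$ satisfies the Osterwalder--Schrader axioms, with a unique vacuum and a mass gap at least $m$.
\item[(iii)] The pressure and all connected Schwinger functions $S_n^c$ are analytic in the coefficients of the polynomial, in one complex neighbourhood of $P$. There
\begin{align}\label{tree}
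|S_n^c(f_1,\dots,f_n)|\le C^n\,n!\,e^{-m\ell_{w_1,\dots,w_n}}
\end{align}
for test functions $|f_i|\le1$ supported in the unit discs around the $w_i$.
\end{enumerate}
Consequently $\mathcal R$ is open and is exactly the set where $\alpha$ is analytic. For every $P\in\mathcal P$, the set $\{h\in\mathbb R: P-h\phi\notin\mathcal R\}$ is closed and has measure zero.
\end{theorem}

The last two sentences follow from (iii), since analyticity implies \eqref{chi} and a convex function of $h$ is twice differentiable almost everywhere. From now on $P\in\mathcal R$ is fixed.

We work on the lattice of centres of the dyadic squares of side $\eps=2^{-k_0}$. Lattice functions are regarded as piecewise constant, and $\gamma$ also denotes the lattice free field. Put $M=\eps^{-3}$. For a region $D$ and values $|\zeta|\le M$ outside it, let
\begin{align}
\mu_D^\zeta(d\phi)\propto
\exp\Big\{-\tfrac12\sum_{xy}(\phi_x-\phi_y)^2-\int_D\big(\tfrac12\phi^2+\wick{P(\phi)}\big)\Big\}
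\prod_{x\in D}\mathbf 1_{|\phi_x|\le M}\,d\phi_x ,
\end{align}
where $\phi=\zeta$ off $D$ and the sum runs over the edges touching $D$. By the FKG inequality, $\mu_D^\zeta$ increases stochastically with $\zeta$. The extreme conditions $\zeta=\pm M$ are denoted by $\pm$.

Let $\langle\cdot\rangle$ be the corresponding measure on the torus of integer side $R$, and $\alpha_{\eps,R}$ its pressure relative to the periodic free field. We use the following results of Guerra, Rosen and Simon \cite{GRS1,GRS2}. As $\eps\to0$, the lattice versions of $\nu_{P,g}$ and of the periodic measure converge with their moments to the continuum ones, and their densities with respect to the free field stay bounded in $L^2$. Moreover
\begin{align}\label{pressure}
\lim_{R\to\infty}\lim_{\eps\to0}\alpha_{\eps,R}=\alpha\quad\text{on }\mathcal P .
\end{align}
The condition $|\phi|\le M$ on a bounded set does not affect these facts, since its Gaussian probability tends to one. By convexity, \eqref{pressure} is locally uniform. We always let $\eps\to0$ before $R\to\infty$. The chessboard estimate for reflections between sites \cite{FILS} states that, for real polynomials $Q_x$ depending on the site,
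\begin{align}\label{chess}
\big\langle e^{-\int\wick{Q_x(\phi_x)}\,dx}\big\rangle
\le\exp\int\big(\alpha_{\eps,R}(P+Q_x)-\alpha_{\eps,R}(P)\big)\,dx .
\end{align}

Take independent fields $\phi\sim\mu_D^\zeta$ and $\phi'\sim\mu_D^{\zeta'}$, and put $\psi=\phi-\phi'$. Open each edge $xy$ touching $D$ independently with probability $1-e^{-(\psi_x\psi_y)_+}$. Call the joint law $\PP_D^{\zeta,\zeta'}$. The weight of a closed edge depends on $\psi$ only through $e^{-(|\psi_x|+|\psi_y|)^2/4}$. Hence exchanging $\phi$ and $\phi'$ on clusters that avoid $D^{\mathsf c}$ preserves the law. On the torus, all clusters can be exchanged.

For a region $B\subset D$, let $\CC_B$ be the set of sites of $B$ joined to $B^{\mathsf c}$ by an open path on which $\psi>0$. With the usual uniform variables on the edges, $\CC_B$ increases with $\phi$ and decreases with $\phi'$. We obtain three facts.
\begin{enumerate}
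\item[(a)] We have $\CC_D\cap B\subset\CC_B$. Given the fields outside $B$ and the edges not touching $B$, the set $\CC_B$ is stochastically dominated by its version under $\PP_B^{+-}$.
\item[(b)] If $\zeta\ge\zeta'$, then $\EE\,\psi_x=\EE[\,|\psi_x|\,;x\in\CC_D]$ for $x\in D$.
\item[(c)] If $\zeta\ge\zeta''\ge\zeta'$ and $A\subset D$, then
\begin{align}\label{minor}
\mu_D^{\zeta''}(\phi|_A\in\cdot\,)\ge
\PP_D^{\zeta,\zeta'}(\phi|_A\in\cdot\,,\ \CC_D\cap A=\varnothing).
\end{align}
\end{enumerate}
To see (c), note that under $\PP_D^{\zeta,\zeta''}$ the fields $\phi'|_A$ and $\phi|_A$ have the same law on the event $\CC_D\cap A=\varnothing$. For fixed $\phi$ this event increases with $\phi'$, so we may then lower $\zeta''$ to $\zeta'$.

\begin{theorem}\label{decay}
There are $C,m,\eps_0>0$ such that, for all $\eps\le\eps_0$, all regions $D$ and all boxes $b\subset D$,
\[
\PP_D^{+-}(\CC_D\cap b\ne\varnothing)\le Ce^{-m\dist(b,D^{\mathsf c})}.
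\]
\end{theorem}

By Theorem \ref{decay} and \eqref{minor}, the marginals on $A$ of all the $\mu_D^\zeta$ are within $C|A|e^{-m\dist(A,D^{\mathsf c})}$ of each other in total variation. Let $\nu,\nu'$ be cutoff or periodic measures with the full interaction within distance $r$ of $A$. Then
\[
|\nu(OO')-\nu'(O)\nu(O')|\le C|A|e^{-mr}\|O\|_\infty\,\nu(|O'|)
\]
whenever $O'$ depends on the field at distance more than $r$ from $A$. This passes to the continuum for bounded continuous cylinder functions, and then for all bounded functions by density. So the cutoff and periodic measures converge locally in total variation to one limit $\nu_P$, and the estimate in (i) holds. A Gibbs state is locally absolutely continuous with respect to $\gamma$ and has the same conditional expectations, so it equals $\nu_P$.

The family of cutoffs is Euclidean invariant, hence so is $\nu_P$. Symmetric cutoffs give reflection positivity. By (i), bounded local observables cluster at rate $m$, and they span a dense subspace of the physical Hilbert space. This proves (ii) except for the regularity axiom, which follows from \eqref{tree}.

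For (iii) we resample the field in three steps. Let $L$ be large and even, let $W=\lceil\sqrt L\,\rceil$, and let $R$ be a multiple of $L$. We use the following sets, their translates by $L\mathbb Z^2$, and the images of these under the exchange of coordinates:
\begin{align*}
&\text{the face }[1,L-1]^2, &&\text{with core }[W,L-W]^2;\\
&\text{the strip }S=[2W,L-2W]\times[-W,W], &&\text{with cut }S^\circ=[\tfrac L2-1,\tfrac L2+1]\times[-W,W].
\end{align*}
The long sides of a strip border two cores. The complement of all cores and cuts consists of separate crosses, one around each point of $L\mathbb Z^2$. A \emph{sweep} resamples from the conditional law first all faces, then all strips, and then all crosses. It preserves $\langle\cdot\rangle$.

\begin{theorem}\label{strip}
Sample $\omega$ from $\mu^0_{[-3L,3L]^2}$. Let $\zeta^\pm$ equal $\omega$ along the long sides of $S$ and $\pm M$ at its ends. Then
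\[
\lim_{L\to\infty}\limsup_{\eps\to0}\
\EE_\omega\,\PP_S^{\zeta^+,\zeta^-}(\CC_S\cap S^\circ\ne\varnothing)=0 .
\]
\end{theorem}

We realize the updates as independent random maps, using \eqref{minor}. An update of a face \emph{succeeds} if the core is drawn from the minorizing measure, which does not depend on the boundary values. By Theorem \ref{decay} this has probability $1-o(1)$ as $L\to\infty$. An update of a strip succeeds if the cut is drawn from the minorizing measure associated with the values along its long sides. That measure does not depend on the values at the ends. By \eqref{minor}, the joint law of two successful cores is within $o(1)$ of the corresponding marginal of $\omega$. So by Theorem \ref{strip}, two adjacent faces and the strip between them all succeed with probability $1-o(1)$. If the four faces and four strips around a cross succeed, the new field on the cross does not depend on the input of the sweep.

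Divide the torus into \emph{cells} of side $L$. Assign the randomness of each update to a cell that it meets, and denote by $\xi_{x,t}$ the randomness of cell $x$ in sweep $t$. These variables are independent. The output in $x$ depends only on $\xi_{y,t}$ and on the input in $y$, for $|y-x|_\infty\le5$. There is also an event determined by these $\xi_{y,t}$, of probability $1-q$, on which it does not depend on the input. Off this event we call $(x,t)$ \emph{bad}. The number $q$ is as small as we wish for $L$ large and $\eps$ small.

Run the sweeps from the past, with $t=0$ the last one. The \emph{history} of $x$ starts from $(x,0)$. Whenever it contains a bad point $(y,t)$, we add all $(y',t+1)$ with $|y'-y|_\infty\le5$. Let $H_x$ be the set of cells within distance $5$ of the spatial projection of the history. It is connected. The event $H_x=H$, and the final field in $x$ on this event, depend only on the $\xi_{y,t}$ with $y\in H$.

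For a set $I$ of cells put $H_I=\bigcup_{x\in I}H_x$. The bad points of these histories form a forest rooted in $I\times\{0\}$. There are at most $2^{|I|}C^k$ such sets of size $k$. Each is bad with probability at most $q^{k/C}$, and gives $|H_I|\le C(|I|+k)$. Thus for any given $a$ we can fix $L$ so that
\begin{align}\label{history}
\PP(|H_I|\ge k)\le C_a^{|I|}e^{-ak}.
\end{align}
In particular the histories are finite, and the final field has law $\langle\cdot\rangle$.

Let $Q$ be a complex polynomial of degree at most $2p$ with coefficients bounded by $\delta$, and let $J$ be a complex source with $\|J\|_\infty\le\delta$. For a cell $x$ put
\[
Y_x=\int_x\big(J\phi-\wick{Q(\phi)}\big),\qquad F_x=e^{Y_x}-1 .
\]
For $s\ge1$ we have $|F_x|\le s^{-1}\sum_{\pm,\pm}e^{s(\pm\operatorname{Re}Y_x\pm\operatorname{Im}Y_x)}$. Take $s=\delta_0/\delta$, with $\delta_0$ small compared to the leading coefficient of $P$. Then \eqref{pressure} and \eqref{chess} give
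\begin{align}\label{small}
\Big\|\prod_{x\in I}F_x\Big\|_2\le(C_L\delta)^{|I|}.
\end{align}
Expand $\prod_x(1+F_x)$ and group the selected cells according to the overlaps of the sets $H_x$. By independence,
\begin{gather}
\Big\langle e^{\int(J\phi-\wick{Q(\phi)})}\Big\rangle
=\sum_{\{\Gamma_i\}\ \mathrm{disjoint}}\ \prod_i w(\Gamma_i),\label{polymer}\\
w(\Gamma)=\sum_{\varnothing\ne I\subset\Gamma}
\EE\Big[\prod_{x\in I}F_x\,;\ H_I=\Gamma,\ (H_x)_{x\in I}\text{ has a connected overlap graph}\Big].\notag
\end{gather}
Here the $\Gamma$ are connected sets of cells. By \eqref{history}, \eqref{small} and the Cauchy--Schwarz inequality,
\[
|w(\Gamma)|\le e^{-a|\Gamma|/2}\big(1+C_a^{1/2}C_L\delta\big)^{|\Gamma|}\le e^{-a|\Gamma|/4}
\]
for small $\delta$. We take $a$ to be a large absolute constant. The Koteck\'y--Preiss theorem \cite{KP} then writes the logarithm of \eqref{polymer} as a sum over connected sets,
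\begin{align}\label{log}
\sum_\Gamma\Phi_\Gamma(Q,J|_\Gamma),\qquad
\sum_{\Gamma\ni x}e^{|\Gamma|}\sup_{Q,J}|\Phi_\Gamma|\le1,
\end{align}
with analytic terms. The radius $\delta$ does not depend on $\eps$ or $R$.

At $J=0$, \eqref{log} extends $\alpha_{\eps,R}(P+Q)-\alpha_{\eps,R}(P)$ to a uniformly bounded analytic function of $Q$. By \eqref{pressure} and Vitali's theorem, $\alpha$ is analytic near $P$. In particular $P+Q\in\mathcal R$ for small real $Q$, so its periodic measures converge. Their moments converge too, by \eqref{chess}.

Now take $J=\sum_it_if_i$ and apply Cauchy's formula on $|t_i|=\delta/n$. Only sets $\Gamma$ meeting all the supports contribute to $S^c_n$, and these have $|\Gamma|\ge c\,\ell_{w_1,\dots,w_n}-Cn$. Since $n^n\le e^nn!$, we obtain \eqref{tree} after decreasing $m$. Vitali's theorem carries the bound and the analyticity to the limit. This proves Theorem \ref{main}, given Theorems \ref{decay} and \ref{strip}.

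\section{Estimation}

Constants depend only on $P$ unless indicated. Each estimate holds for $\eps$ sufficiently small, depending on the regions and parameters involved but not on the boundary values.

Let $\tilde\mu_D^\zeta$ be $\mu_D^\zeta$ without the conditions $|\phi_x|\le M$. Integration by parts shows that $\sum_{x\in D}\phi_x\,\partial/\partial\phi_x$ applied to the action has expectation $\eps^{-2}|D|$. Interior edges contribute nonnegative terms. Moreover $\phi_x(\phi_x-\zeta_y)\ge-\zeta_y^2$ and $\phi\,\wick{P'(\phi)}\ge c\phi^{2p}-C|\ln\eps|^p$. Therefore
\begin{align}\label{crude}
\tilde\mu_D^\zeta\Big(\int_D\phi^{2p}\Big)\le C_D\,\eps^{-2}(1+\max\zeta^2).
\end{align}
For $|\zeta|\le M$ this gives $\tilde\mu_D^\zeta(\max|\phi|>M)\le C_D\eps^2$. So in a fixed region the two measures differ by $o(1)$ in total variation, and we pass between them freely when estimating probabilities.

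We first bound the field uniformly in the boundary values. Put $\kappa=1/(4p)$ and
\[
\En_B(v)=\sum_{xy\text{ touching }B}(v_x-v_y)^2+\int_B\big(1+|v|^{2p}\big).
\]

\begin{lemma}\label{haar}
For $X\sim\gamma$ and a box $b$ there is $\mathcal N_b(X)\ge1$, with all moments bounded uniformly in $\eps$, such that for $1\le j\le2p$ and all functions $v_i$,
\[
\Big|\int_b v_1\cdots v_{2p-1}\,\wick{X^j}\Big|\le\mathcal N_b(X)\max_i\En_b(v_i)^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
Let $E_k$ average over dyadic squares of side $2^{-k}$, and let $\En=\max_i\En_b(v_i)\ge1$. Put $\theta=1/(2p)$ and $1/r=(1-\theta)/(2p)+\theta/2$. The Poincar\'e inequality and interpolation give $\|v_i-E_kv_i\|_r\le C2^{-k\theta}\En^{1/r}$. Since $(2p-2)/(2p)+1/r\le1-\kappa$, H\"older's inequality gives, for $G=\prod_iv_i$,
\[
\|G-E_kG\|_{1/(1-\kappa)}\le2\Big\|G-\prod_iE_kv_i\Big\|_{1/(1-\kappa)}\le C2^{-k\theta}\En^{1-\kappa}.
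\]
Also $\|G\|_{1/(1-\kappa)}\le\En^{1-\kappa}$. Expanding $G$ in martingale differences proves the bound with
\[
\mathcal N_b=1+C\sum_{j\le2p}\sum_{k\le k_0}2^{-k\theta}\|E_k\wick{X^j}\|_{L^{1/\kappa}(b)}.
\]
The covariance of $X$ is logarithmic, so $E_k\wick{X^j}$ has variance at most $C(1+k)^j$. Hypercontractivity bounds the moments of $\mathcal N_b$.
\end{proof}

\begin{lemma}\label{couple}
Let $F\subset D$ be regions, with $F$ possibly empty. Let $X_0\sim\gamma$, and let $v_0$ be a random function with $\EE\,\En_b(v_0)\le K$ for all boxes $b\subset D$. Given these, let $\phi$ have law $\tilde\mu_{D\setminus F}$, with values $X_0+v_0$ on $F$ and fixed values $|\zeta|\le M$ off $D$. Then there is a coupling $\phi=X+v$ with $X\sim\gamma$ and
\[
\EE\,\En_b(v)\le C_K\qquad\text{whenever }\dist(b,D^{\mathsf c})\ge2 .
\]
\end{lemma}

When $F$ is empty we always take $v_0=0$.

\begin{proof}
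Condition on $(X_0,v_0)$. In $D\setminus F$ run the Langevin dynamics of $\phi$, and that of the free field $X$ with boundary values $X_0$, driven by the same noise. Averaging in time gives a jointly stationary law. Unconditionally $X\sim\gamma$. The difference $v$ equals $v_0$ on $F$ and solves $\dot v=(\Delta-1)v-\wick{P'(X+v)}$ in $D\setminus F$. By stationarity, for a cutoff $\rho$ supported in $D$,
\begin{align}\label{station}
\EE\int\rho\,(v-v_0)\Big((1-\Delta)v+P'(v)+\sum_{j\ge1}\frac{P^{(j+1)}(v)}{j!}\wick{X^j}\Big)=0 .
\end{align}

Let $B_s$ be $b$ enlarged by $s\in[0,1]$, and put $e(s)=\EE\,\En_{B_s}(v)$. For $s'-s\ge10\eps$, choose $0\le\rho\le1$ equal to one on $B_s$ and its neighbouring sites, supported in $B_{(s+s')/2}$, and with gradient at most $C/(s'-s)$. We have
\[
(v-v_0)P'(v)\ge c|v|^{2p}-C(1+|v_0|^{2p}).
\]
After summation by parts, the term containing $\nabla\rho$ is at most
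\[
C(s'-s)^{-1}\big(\En_{B_{s'}}(v)+\En_{B_{s'}}(v_0)\big)^{3/4}.
\]
To the terms with $j\ge1$ we apply Lemma \ref{haar}. The factors are $\rho(v-v_0)$, constants, and copies of $\rho'v$, where $\rho'$ is a second cutoff supported in $B_{s'}$ and equal to one on the support of $\rho$. Thus \eqref{station} and H\"older's inequality give
\[
e(s)\le C_K(s'-s)^{-2}e(s')^{1-\kappa}.
\]
Iterate along $s_i=1-1/(i+1)$ for $i\le I=\lfloor\eps^{-1/3}\rfloor$. Since $e(1)\le\eps^{-C}$ by \eqref{crude},
\[
\ln e(0)\le\sum_{i\ge0}(1-\kappa)^i\ln\big(C_K(i+2)^4\big)+C(1-\kappa)^I|\ln\eps|\le C_K'. \qedhere
\]
\end{proof}

Let $\gamma_U^\phi$ be the free field in $U$ with boundary values $\phi$, and let $H$ denote relative entropy.

\begin{lemma}\label{entropy}
In the setting of Lemma \ref{couple}, let $U\subset D\setminus F$ be a region at distance at least $2$ from $D^{\mathsf c}$. Then
\begin{align}\label{L2}
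\EE\ln\big\|d\tilde\mu_U^\phi/d\gamma_U^\phi\big\|_{L^2(\gamma_U^\phi)}\le C_K|U| .
\end{align}
If $F$ is empty and $A$ is a region at distance at least $3$ from $D^{\mathsf c}$, then
\begin{align}\label{reverse}
H\big(\gamma|_A\,\big\|\,\tilde\mu_D^\zeta|_A\big)\le C|A| .
\end{align}
\end{lemma}

\begin{proof}
Condition on $(X,v)$. Let $X'$ be $X$ resampled in $U$ as a free field, with expectation $\EE'$. Let $\bar v$ solve $(1-\Delta)\bar v=0$ in $U$ and equal $v$ outside. Then $\gamma_U^\phi$ is the law of $X'+\bar v$. Put
\[
V(\phi)=\int_U\wick{P(\phi)},\qquad Z_s=\gamma_U^\phi(e^{-sV}),\qquad
\Xi=\sum_{b\subset U}\big(\En_b(v)+\EE'\mathcal N_b(X')^{1/\kappa}\big).
\]
We have $\EE\,\Xi\le C_K|U|$.

Let $\|u\|^2$ be $\int_Uu^2$ plus the sum of $(u_x-u_y)^2$ over the edges touching $U$. The Gibbs variational principle and Talagrand's Gaussian transport inequality \cite{Ta} give
\[
\ln Z_s\le\EE'\sup_u\big\{-sV(X'+\bar v+u)-\tfrac12\|u\|^2\big\},
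\]
where $u$ vanishes off $U$. Here $\|u\|^2=\|\bar v+u\|^2-\|\bar v\|^2$ and $\|\bar v\|^2\le\|v\|^2\le C\Xi$. So Lemma \ref{haar} and Young's inequality give $\ln Z_s\le C\Xi$ for $s=1,2$.

Let $v'=v$ off $U$ with $\En_U(v')\le C\Xi$, and let $\pi$ be the law of $X'+v'$. By Lemma \ref{haar},
\begin{align}\label{competitor}
0\le H(\pi\|\tilde\mu_U^\phi)=\tfrac12\|v'-\bar v\|^2+\EE'V(X'+v')+\ln Z_1\le C\Xi+\ln Z_1 .
\end{align}
Taking $v'=v$ shows $\ln Z_1\ge-C\Xi$. The squared norm in \eqref{L2} is $Z_2/Z_1^2$, so \eqref{L2} follows.

For \eqref{reverse}, let $U$ be $A$ enlarged by one layer of boxes, and multiply $v$ by a cutoff to obtain $v'$ vanishing on $A$. After averaging over $(X,v)$, the marginals on $A$ of $\pi$ and $\tilde\mu_U^\phi$ become those of $\gamma$ and $\tilde\mu_D^\zeta$. Now use \eqref{competitor} and the joint convexity of $H$.
\end{proof}

Write $\Lambda_r=[-r,r]^2$. We claim that for integers $r\ge8$ and all $\zeta,\zeta'$,
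\begin{align}\label{surface}
\mu_{\Lambda_r}^\zeta\big|_{\Lambda_{r-7}}\le e^{Cr}\,\mu_{\Lambda_r}^{\zeta'}\big|_{\Lambda_{r-7}} .
\end{align}
Let $Z(\zeta,a)$ be the partition function of the annulus $\Lambda_r\setminus\Lambda_{r-7}$ with inner values $a$. Let $f_{\zeta a}$ be the density of the field on its middle ring of boxes. By \eqref{reverse} and Jensen's inequality, $\int(f_{\zeta a}f_{\zeta'a'})^{1/2}\ge e^{-Cr}$. The ring separates the two boundaries, so
\[
f_{\zeta a}f_{\zeta'a'}=\frac{Z(\zeta,a')Z(\zeta',a)}{Z(\zeta,a)Z(\zeta',a')}\,f_{\zeta a'}f_{\zeta'a}.
\]
Hence the fraction is at least $e^{-2Cr}$ for all arguments, which proves \eqref{surface}.

Next we show that a disagreement path is visible in the smeared field. The \emph{mass} of a set of sites is the integral of $|\psi|$ over it. Let $b^{(i)}$ be the square of side $2i+1$ concentric with the box $b$. Call $b$ \emph{$\delta$-light} if $b^{(1)}$ contains an open path of diameter at least $1/2$ whose cluster within $b^{(2)}$ has mass at most $\delta$.

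We need two facts about the massless lattice free field $\varphi$ in a rectangle with zero boundary values, with edges opened with probability $1-e^{-2(\varphi_x\varphi_y)_+}$. The resulting clusters are the sign clusters of the metric graph free field.
\begin{itemize}
\item By Lupu's theorem \cite{Lu}, they are the clusters of the metric graph loop soup of intensity $1/2$, whose occupation field is $\varphi^2/2$.
\item By the existence and convergence theorems of Aru, Lupu and Sep\'ulveda \cite{ALS}, the clusters, ordered by diameter and carrying the measures $|\varphi|\,dx$, converge as $\eps\to0$ to the excursions of the continuum field. These carry nonzero measures, and only finitely many exceed a given diameter.
\end{itemize}
In particular, for each $d>0$,
\begin{align}\label{ALS}
\lim_{\delta\to0}\limsup_{\eps\to0}\
\PP\big(\text{some cluster of diameter}\ge d\text{ has }\textstyle\int|\varphi|\le\delta\big)=0 .
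\end{align}

\begin{lemma}\label{light}
Let $\phi,\phi'$ be as in Lemma \ref{couple}, conditionally independent given $(X_0,v_0)$, with outer values $\zeta,\zeta'$. Suppose that $b\subset D\setminus F$, that $\dist(b,D^{\mathsf c})\ge6$, and that $U=b^{(4)}\setminus F$ is a rectangle. For each $\theta>0$ there is $\delta=\delta(\theta,K)>0$ such that $b$ is $\delta$-light with probability at most $\theta$.
\end{lemma}

\begin{proof}
Condition on both fields outside $U$. By \eqref{L2}, their density with respect to $\gamma_U^\phi\otimes\gamma_U^{\phi'}$ has a tight $L^2$ norm. Under this Gaussian measure, $\psi$ is $\sqrt2$ times a massive Dirichlet field plus the $(1-\Delta)$-harmonic extension $u$ of its boundary values. The norm $\|u\|_{L^2(U)}$ is tight by Lemma \ref{couple}. Indeed, the harmonic extension of $X$ has variance at most $C(1+|\ln\dist(x,U^{\mathsf c})|)$ at $x$, and that of $v$ has bounded expected energy.

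Let $\rho$ be a cutoff equal to one on $b^{(2)}$ and supported in $b^{(3)}$. Since $u=0$ on $F$, the function $\rho u$ vanishes off $U$. Testing the equation for $u$ against $\rho^2u$ gives $\|\rho u\|\le C\|u\|_{L^2(U)}$. A Cameron--Martin shift of tight norm therefore removes $u$ from $b^{(2)}$. Removing the mass term costs a density bounded in $L^2$. It is thus enough to treat $\psi=\sqrt2\varphi$, with $\varphi$ the massless Dirichlet field in $U$. There are finitely many shapes $U$.

Let $\mathcal L$ be the loop soup of $\varphi$, and let $\mathcal L'$ consist of the loops staying in $U'=U\cap b^{(2)}$. The soup $\mathcal L'$ describes the Dirichlet field of $U'$, and has a smaller occupation field and smaller clusters. Consider a path as in the definition of lightness. If it meets no loop of $\mathcal L\setminus\mathcal L'$, it lies in a cluster of $\mathcal L'$, and \eqref{ALS} applies.

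Otherwise it meets an arc in $U'$ of a loop of $\mathcal L\setminus\mathcal L'$, and this arc joins $b^{(1)}$ to $U\setminus U'$. The loop soup converges to the Brownian loop soup \cite{LT}. Hence the number of such arcs and the inverse of their distance from $\partial U$ are tight. The arcs are independent of $\mathcal L'$. Choose a point in $b^{(1)}$ on each arc. The Brownian loop soup has arbitrarily small loops around any given point. So, with probability tending to one as $d\to0$, each chosen point is surrounded by a loop of $\mathcal L'$ of diameter between $d$ and $1/2$. The arc must meet that loop. The path is then connected within $U'$ to a cluster of $\mathcal L'$ of diameter at least $d$, and \eqref{ALS} applies again.
\end{proof}

The following lemma says that a walk is nearly straight at some scale. A \emph{walk} is a sequence of boxes in which consecutive ones are equal or share a side.

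\begin{lemma}\label{tube}
For $0<\eta<1/4$ there is $k_1$ such that the following holds for all large $n$. There are families $\mathcal T_k$ of regions, $0\le k\le k_1$, with
\[
\#\mathcal T_k\le(C/\eta)^{C2^k},\qquad |T|\le A_k:=C\eta2^{-k}n^2\quad(T\in\mathcal T_k),
\]
where $C$ is absolute. For every walk $b_1,\dots,b_n$ starting in $\Lambda_n$, some $T\in\bigcup_k\mathcal T_k$ contains $b_i^{(2)}$ for all but $\eta n$ indices $i$.
\end{lemma}

\begin{proof}
Rescale the walk to a $1$-Lipschitz curve $z$ on $[0,1]$. Let $z_k$ be its linear interpolation at the multiples of $2^{-k}$. The derivatives $z_k'$ form a martingale bounded by one. Fix $j$ with $2^{-j}\le\eta/2$. By orthogonality, some $k\le k_1=j\lceil8\eta^{-3}\rceil$ satisfies $\|z_{k+j}'-z_k'\|_2^2\le\eta^3/8$.

The dyadic intervals of length $2^{-k}$ on which the mean of $|z_{k+j}'-z_k'|$ exceeds $\eta/2$ have total length at most $\eta/2$. On the other intervals, $|z-z_k|\le\eta2^{-k}$. Round the vertices of $z_k$ to the grid of spacing $\eta2^{-k}$, and take the $3\eta2^{-k}$-neighbourhood of the resulting polygon. Scale back, and let $T$ be the union of the boxes meeting this set. There are at most $C(2^k/\eta)^2$ choices for the first vertex and $(C/\eta)^2$ for each further one.
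\end{proof}

We will use twice that, for fixed $c>0$,
\begin{align}\label{sum}
\sum_{k\ge0}(C/\eta)^{C2^k}e^{-c2^k/\eta}\longrightarrow0\qquad(\eta\to0).
\end{align}
Let $N$ be the number of boxes met by $\CC_D$. The next lemma is the only place where \eqref{chi} enters.

\begin{lemma}\label{first}
For every integer $r\ge1$, $\EE_{\Lambda_r}^{+-}N\le Cr$.
\end{lemma}

\begin{proof}
We start with two independent copies on a large torus, divided into blocks of side $n$. Call a block $B$ \emph{crossed} if an open path joins it to the complement of the concentric square $3B$. We claim that for every $q>0$ there is $n$ such that, for $R$ large and $\eps$ small,
\begin{align}\label{peierls}
\PP(j\text{ given blocks are all crossed})\le q^j .
\end{align}
By passing to a fixed fraction of the blocks, we may assume that the squares $7B$ are disjoint. A crossing path visits all boxes of a self-avoiding walk of length $n$ starting in $B$. We distinguish two cases.

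In the first case, at least half of these boxes are $\delta$-light. Apply Lemma \ref{light} with $F=\varnothing$ and the Markov property to well separated boxes. There are at most $n^28^n$ choices of the walk and of its light boxes. Hence this case occurs in $j$ given blocks with probability at most $(n^28^n\theta^{cn})^j$. We fix $\theta$, and with it $\delta$, so that this is at most $(n^22^{-n})^j$.

In the second case, Lemma \ref{tube}, translated to $B$, gives some $T\in\mathcal T_k$ containing $b^{(2)}$ for at least $n/4$ boxes $b$ of the walk that are not light. The cluster of the path then has mass at least $\delta n/100$ in $T\cap5B$. Fix such a set $T_i$ of level $k_i$ for each of $j$ blocks $B_i$, and put
\[
t_k=\frac{\delta n}{400\chi A_k},\qquad f=\sum_it_{k_i}\mathbf 1_{T_i\cap5B_i}.
\]
For large $n$ the finitely many numbers $t_k$ lie in $(0,1]$. By \eqref{chi}, \eqref{pressure} and \eqref{chess},
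\[
\EE\,e^{\int f\psi}=\big\langle e^{\int f\phi}\big\rangle\big\langle e^{-\int f\phi}\big\rangle
\le\prod_ie^{2\chi t_{k_i}^2A_{k_i}} .
\]
Given $|\psi|$ and the edges, the signs of the clusters are independent and uniform. So the left side is the expectation of the product of $\cosh\int f|\psi|$ over all clusters. We keep only the at most $j$ clusters just found, and use $\cosh x\ge e^x/2$. The probability of the second case with these sets $T_i$ is therefore at most
\[
\prod_i2\exp\big(-t_{k_i}\delta n/100+2\chi t_{k_i}^2A_{k_i}\big)
=\prod_i2\exp\big(-c\,\delta^22^{k_i}/(\chi\eta)\big).
\]
By \eqref{sum}, the sum over $T_i$ of each factor is small for small $\eta$. One of the two cases occurs in at least half of the blocks. Choosing first $\eta$ and then $n$ proves \eqref{peierls}.

Now place $\Lambda_r$ in the torus. By \eqref{surface}, the law of the fields and edges inside $\Lambda_{r-7}$ under $\PP^{+-}_{\Lambda_r}$ is at most $e^{Cr}$ times their law on the torus. At most $Cr$ blocks lie within distance $2n+7$ of $\partial\Lambda_r$. Suppose that $\CC_{\Lambda_r}$ meets exactly $j$ further blocks. These are all crossed, and they form a connected set together with the boundary blocks. There are at most $C^{j+r}$ such sets, with $C$ absolute. So this event has probability at most $e^{Cr}C^{j+r}q^j$. Fix $q$ small. Then $j$ has expectation $O(r)$, and $N\le n^2(j+Cr)$.
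\end{proof}

If $\dist(b,D^{\mathsf c})\ge3r$, then every translate of $\Lambda_r$ containing $b$ lies in $D$. Apply (a) to these translates and average over the $4r^2$ positions of $b$. Lemma \ref{first} gives
\begin{align}\label{onearm}
\PP_D^{+-}(\CC_D\cap b\ne\varnothing)\le\frac{C}{1+\dist(b,D^{\mathsf c})}.
\end{align}

\begin{proof}[Proof of Theorem \ref{decay}]
Let
\[
\vartheta(r)=\PP^{+-}_{\Lambda_{2r}}\big(\CC_{\Lambda_{2r}}\cap\Lambda_r\ne\varnothing\big).
\]
We first show that $\limsup_{\eps\to0}\vartheta(r)$ can be made arbitrarily small. Fix a large integer $K$, take $r$ large and even, and put $n=Kr$. By Lemma \ref{first}, $\PP(N>n)\le C/K$.

Suppose that $N\le n$ and that $\CC_{\Lambda_{2r}}$ reaches $\Lambda_r$. Then it visits all boxes of a self-avoiding walk in $\Lambda_{3r/2}$, of length at most $n$, from $\Lambda_r$ to $\partial\Lambda_{3r/2}$. This walk has $r/2$ boxes in distinct columns or $r/2$ boxes in distinct rows. Extend it to length $n$ by repeating its last box, and apply Lemma \ref{tube} with $\eta<1/(4K)$. At least $r/4$ of these boxes lie in some $T\in\mathcal T_k$.

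Fix this $T$. Put $s=\lceil\sigma\eta2^{-k}n\rceil$, where $\sigma$ will depend only on $K$, and take $\eta$ so small that $s\le r/10$. Cover $\Lambda_{3r/2}$ by a grid of squares $B$ of side $s$. Let $N_B$ be the number of boxes of $T\cap B$ met by $\CC_{3B}$, and put
\[
Y=\sum_B\min(1,N_B/s).
\]
A square contains at most $s$ of the selected boxes. Hence $Y\ge r/(4s)$ on our event.

By (a) and \eqref{onearm}, the conditional expectation of $N_B/s$, given everything outside $3B$, is at most $C|T\cap B|/s^2$. Split the squares into sixteen classes in which the squares $3B$ are separated. Use H\"older's inequality between the classes, and $e^{16y}\le1+Cy$ for $0\le y\le1$ within each class. This gives
\[
\ln\EE\,e^Y\le\frac{C|T|}{s^2}\le\frac{CKr}{\sigma s}\le\frac r{8s},
\]
where we now fix $\sigma=8CK$. Therefore
\[
\PP\big(Y\ge r/(4s)\big)\le e^{-r/(8s)}\le e^{-c_K2^k/\eta}.
\]
By \eqref{sum}, the sum over all $T$ is at most $1/K$ for small $\eta$. So $\vartheta(r)\le C/K$ for $r$ large and $\eps$ small. Only finitely many regions were used, so one threshold $\eps_0$ suffices.

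Now let $D$ be arbitrary, and tile the plane by translates of $\Lambda_r$. A path of $\CC_D$ from $b$ to $D^{\mathsf c}$ visits a self-avoiding chain of
\[
j\ge c\,\dist(b,D^{\mathsf c})/r-C
\]
tiles whose doubles lie in $D$. At least $j/9$ of these doubles are mutually separated. By (a), the probability is at most $4^j\vartheta(r)^{j/9}$. This decays exponentially once $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strip}]
Put $D=[2W,L-2W]\times[-L,L]$ and $F=D\setminus S$. Extend both fields $\phi,\phi'$ by $\omega$ on $F$. The law of $\omega|_F$ lies stochastically between the marginals of $\mu_D^-$ and $\mu_D^+$, and resampling in $S$ is monotone. Hence the law of $\phi$ is dominated by $\mu_D^+$, and the law of $\phi'$ dominates $\mu_D^-$.

By Lemma \ref{couple} in a square of fixed size, the integral of the field over a box far from $D^{\mathsf c}$ has a bounded second moment under $\mu_D^\pm$. Combine this with Theorem \ref{decay} and \eqref{minor}. For every box $b\subset S^\circ$, fact (b) then shows that the expected mass of $\CC_S\cap b^{(2)}$ is at most
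\[
\mu_D^+\Big(\int_{b^{(2)}}\phi\Big)-\mu_D^-\Big(\int_{b^{(2)}}\phi\Big)\le Ce^{-cL}.
\]
If $\CC_S$ meets $b$, then either this mass exceeds $\delta$ or $b$ is $\delta$-light.

Up to an error $o(1)$ in total variation as $\eps\to0$, Lemma \ref{couple} in $[-3L,3L]^2$ writes $\omega=X_0+v_0$, with $\EE\,\En_b(v_0)\le K$ throughout $D$ and $K$ independent of $L$. So Lemma \ref{light} applies to the boxes of $S^\circ$, including those next to $F$. Together with (a) and Theorem \ref{decay}, it gives for every $\theta>0$
\[
\EE_\omega\,\PP_S^{\zeta^+,\zeta^-}(\CC_S\cap b\ne\varnothing)
\le\min\Big\{Ce^{-m\dist(b,F)},\ \theta+\frac{Ce^{-cL}}{\delta(\theta,K)}\Big\}.
\]
The cut has four boxes at each distance from $F$. Sum over $b\subset S^\circ$, let $L\to\infty$, and then let $\theta\to0$.
\end{proof}

\end{document}
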